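\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\A{\mathbf{A}}
\def\Ah{\widehat{\mathbf{A}}}
\def\dv{\operatorname{div}}

\begin{document}

\title{Uniform Null Controllability\\ and Stochastic Homogenization of Heat Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider heat equations in a bounded smooth domain of $\R^d$, $d\ge 3$, whose heat capacity and scalar $C^{1,1}$ conductivity are random with range of dependence $\e$. Almost surely, the cost of null controllability from any open set and in any time is bounded independently of $\e$, and the optimal controls converge to that of the homogenized equation. The proof rests on weighted convergence rates, which yield a Carleman estimate up to the boundary for parameters as large as $\e^{-5/7}$.
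\end{abstract}

\section{\bf Introduction}

This paper is concerned with the cost of null controllability, as $\e\to0$, for the parabolic operator
\begin{equation}
\rho(x/\e)\,\partial_t+\mathcal L_\e,\qquad \mathcal L_\e=-\dv\big(a(x/\e)\nabla\big),
\end{equation}
where the heat capacity $\rho$ and the conductivity $a$ are random scalar functions on $\R^d$ and $d\ge3$. We require that, almost surely, they satisfy the bounds
\begin{equation}\label{ell}
\mu\le a(y)\le \mu^{-1},\qquad \mu\le\rho(y)\le\mu^{-1},
\end{equation}
and the smoothness condition
\begin{equation}\label{smooth}
\|\nabla a\|_\infty+\|\nabla^2a\|_\infty\le M,
\end{equation}
with deterministic $\mu,M>0$. The function $\rho$ is only measurable. We also require stationarity,
\begin{equation}\label{stat}
(a,\rho)(\cdot+z)\ \text{ has the same law as }\ (a,\rho)\quad\text{for } z\in\mathbb Z^d,
\end{equation}
and a unit range of dependence,
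\begin{equation}\label{range}
(a,\rho)|_{E}\ \text{ and }\ (a,\rho)|_{E'}\ \text{ are independent if }\operatorname{dist}(E,E')\ge1.
\end{equation}
A mollified random checkerboard, suitably rescaled, is a typical example. We write $a_\e=a(x/\e)$ and $\rho_\e=\rho(x/\e)$.

Fix a bounded, connected, smooth domain $\Omega\subset\R^d$, a nonempty open set $\omega\subset\Omega$ and a time $T>0$. A \emph{null control} for $\theta\in L^2(\Omega)$ is a function $f\in L^2(\omega\times(0,T))$ for which the solution of
\begin{equation}\label{control}
\left\{
\begin{aligned}
(\rho_\e\partial_t+\mathcal L_\e)v_\e&=f1_\omega&&\text{in }\Omega\times(0,T),\\
v_\e&=0&&\text{on }\partial\Omega\times(0,T),\\
v_\e(\cdot,0)&=\theta&&\text{in }\Omega
\end{aligned}\right.
\end{equation}
vanishes at time $T$. By duality, null controls of size $O(\|\theta\|_{L^2})$ exist uniformly in $\e$ if and only if the solutions of
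\begin{equation}\label{free}
(\rho_\e\partial_t+\mathcal L_\e)u_\e=0\ \text{ in }\Omega\times(0,\infty),\qquad
u_\e=0\ \text{ on }\partial\Omega\times(0,\infty),
\end{equation}
with initial data in $L^2(\Omega)$, satisfy the observability inequality
\begin{equation}\label{obs}
\|u_\e(\cdot,T)\|_{L^2(\Omega)}\le C_T\|u_\e\|_{L^2(\omega\times(0,T))}
\end{equation}
with $C_T$ independent of $\e$. For smooth coefficients and fixed $\e$, this inequality is due to G. Lebeau and L. Robbiano \cite{LR} and to A. Fursikov and O. Imanuvilov \cite{FI}. Their constants involve derivatives of the coefficients and blow up as $\e\to0$.

Our main result is that the best constant stays bounded. No restriction is placed on the frequencies of the solution, and there is no remainder term.

\begin{thm}\label{main}
Let $d\ge3$ and assume \eqref{ell}--\eqref{range}. There is a random variable $\mathcal X\ge1$, all of whose moments are finite, with the following property. Almost surely, for all $0<\e\le1$ and $0<T\le1$, every solution of \eqref{free} satisfies \eqref{obs} with
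$$
C_T=\exp\big(\mathcal X\,T^{-15}\big).
$$
If $\e\le\mathcal X^{-1}$, one may take $C_T=\exp(CT^{-15})$ with a deterministic constant $C$.
\end{thm}

Times $T>1$ are covered by the decay of $\int\rho_\e u_\e^2\,dx$. Let $\widehat\rho\,\partial_t+\mathcal L_0$, with $\mathcal L_0=-\dv(\widehat A\nabla)$, denote the homogenized operator. The following consequence is proved at the end of Section \ref{s5}.

\begin{cor}\label{cor}
Almost surely, for every $T>0$ and $\theta\in L^2(\Omega)$, the null controls $f_\e$ of minimal $L^2$ norm for \eqref{control} satisfy $\|f_\e\|_{L^2}\le CC_T\|\theta\|_{L^2}$. As $\e\to0$ they converge strongly in $L^2(\omega\times(0,T))$ to the null control of minimal norm for $\widehat\rho\,\partial_t+\mathcal L_0$.
\end{cor}

In one dimension, uniform null controllability was established by A. L\'opez and E. Zuazua \cite{LZ} for smooth periodic densities. G. Alessandrini and L. Escauriaza \cite{AE} later treated arbitrary bounded measurable coefficients on an interval. See also \cite{BT} for the convergence of norm and time optimal controls in that setting. The corresponding problem in several dimensions is among the open problems discussed in \cite{Z}. For periodic densities in several dimensions, L. Tebou \cite{Te} obtained uniform controllability after adding a second control that vanishes as $\e\to0$.

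A related line of work concerns unique continuation for periodic elliptic equations. The three-ball inequalities in \cite{KZ,AKS} contain an error term depending on $\e$, while those in \cite{KZZ,Zh} assume a doubling condition. As far as we know, Theorem \ref{main} is the first uniform null controllability result for random media in dimension greater than one.

Our strategy, like that of \cite{LZ}, is to let the dissipation of high frequencies pay for a control cost that is large in $\e$. Since $a$ is scalar, the Liouville transformation reduces $\mathcal L_\e$ to the Laplacian with a potential of size $\e^{-2}$. This leads to a cost $\exp(C\e^{-4/3})$; compare \cite{FZ,BK} for the exponent. On the other hand, a uniform Carleman estimate with parameter $\tau$ controls the eigenvalues up to $c\tau^2$, and the remaining modes decay like $\exp(-cT\tau^2)$. We therefore need to reach $\tau\gg\e^{-2/3}$.

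First-order homogenization does not get there. At wavelength $1/\tau$ its relative error is of order $\e\tau$, and a Carleman estimate loses a factor $\tau^{1/2}$. The product is small only if $\tau\ll\e^{-2/3}$. The next theorem passes this barrier. To state it, shrink $\omega$ so that $\overline\omega\subset\Omega$, and let $\psi_0\in C^\infty(\overline\Omega)$ satisfy
\begin{equation}\label{psi}
0<\psi_0\le1\text{ in }\Omega,\qquad \psi_0=0\text{ on }\partial\Omega,\qquad\nabla\psi_0\ne0\text{ on }\overline\Omega\setminus\omega.
\end{equation}
Such a function is constructed in \cite[Lemma 1.1]{FI}. Let $\T=\R/2\pi\mathbb Z$, and on $\Omega\times\T$ define
\begin{equation}\label{weight}
\mathcal P_\e=\mathcal L_\e-\rho_\e\partial_s^2,\qquad
\varphi(x,s)=\exp\big(\nu(\psi_0(x)+2\cos s)\big).
\end{equation}

\begin{thm}\label{carleman}
Under the assumptions of Theorem \ref{main}, there are deterministic constants $\nu,\tau_0,C\ge1$ and a random $\e_0\in(0,1]$, with all moments of $\e_0^{-1}$ finite, such that the following holds. If $\e\le\e_0$ and $\tau_0\le\tau\le\e^{-5/7}$, then
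\begin{equation}\label{carl}
\|e^{\tau\varphi}U\|_{L^2(\Omega\times\T)}\le C\tau^{-3/2}\|e^{\tau\varphi}\mathcal P_\e U\|_{L^2(\Omega\times\T)}+C\|e^{\tau\varphi}U\|_{L^2(\omega\times\T)}
\end{equation}
for every $U\in H^1_0(\Omega\times\T)$ with $\mathcal P_\e U\in L^2(\Omega\times\T)$.
\end{thm}

Two observations lead to Theorem \ref{carleman}. In a weak norm, the interior homogenization error is of order $(\e\tau)^{4/3}$, up to a small power of $\e^{-1}$, because the term of order $\e\tau$ averages to zero. The boundary layer is larger. However, it is bounded by the normal derivative of the homogenized solution, which the Carleman estimate controls with no loss of $\tau^{1/2}$.

Improved error estimates in weak norms were obtained in \cite{BFFO} by means of second-order correctors. We use duality instead, so the only quantitative result needed from stochastic homogenization is the first-order corrector estimate of S. Armstrong, T. Kuusi and J.-C. Mourrat \cite{AKM}. The technique of transferring observability from the homogenized operator to low frequencies, by a corrector estimate combined with a Rellich identity, was used for periodic wave equations by F. Lin and Z. Shen \cite{LS}.

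The scalar form of $a$ and the bound on $\nabla^2a$ enter only in Lemma \ref{high}. The proof of Theorem \ref{carleman} applies equally to symmetric Lipschitz matrices. We do not treat $d=2$, where the fluctuations of the correctors are too large for our argument, and we do not expect the exponents $15$ and $5/7$ to be optimal.

Repeated indices are summed. The constants $C,c>0$ are deterministic and depend only on $d,\mu,M,\Omega,\omega$ and the homogenized coefficients.

\section{Preliminaries}\label{s2}

The indices $i,j,k,l$ range over $0,1,\dots,d$, with $0$ referring to the variable $s$. Functions of $y\in\R^d$ are regarded as independent of $s$. Put $\A=\operatorname{diag}(\rho,a,\dots,a)$ and $\chi_0=0$. For $j\ge1$ let $\chi_j$ be the corrector, that is, the solution of $\dv(a(e_j+\nabla\chi_j))=0$ in $\R^d$ whose gradient is stationary with mean zero. Its additive constant is fixed below. Define
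\begin{equation}
J_j=\A(e_j+\nabla\chi_j),\qquad \Ah e_j=\E\int_{(0,1)^d}J_j,\qquad g_j=J_j-\Ah e_j .
\end{equation}
Then $\dv J_j=0$, and $\Ah=\operatorname{diag}(\widehat\rho,\widehat A)$ is symmetric with eigenvalues in $[\mu,\mu^{-1}]$. Let $H_t=e^{-t\mathcal L_0}$ be the heat semigroup on $\R^d$, and let $\Phi_t$ be its kernel.

The next statement is contained in \cite[Theorem 1]{AKM}, applied to the translates of $a$. See also \cite{GO}.

\begin{thm}\label{akm}
For $1\le j\le d$, $p<\infty$, $y\in\R^d$ and $r\ge1$,
\begin{equation}\label{clt}
\|H_{r^2}\nabla\chi_j(y)\|_{L^p(\P)}+\|H_{r^2}g_j(y)\|_{L^p(\P)}\le C_pr^{-d/2}.
\end{equation}
Moreover, the $L^p(\P)$ norm of $\inf_{c\in\R}\|\chi_j-c\|_{L^2(B(y,2))}$ is at most $C_p$.
\end{thm}

By \eqref{smooth} and Schauder estimates, the moments of $\|\nabla\chi_j\|_{L^\infty(B(y,1))}$ are also bounded uniformly in $y$.

For an integer $\ell\ge1$, consider the cubes $Q=\ell z+(0,\ell)^d$ with $z\in\mathbb Z^d$. Suppose $Z_Q$ has mean zero and depends only on the coefficients in $Q$. By \eqref{range}, these variables form $2^d$ families of independent ones. The Marcinkiewicz--Zygmund inequality then gives
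\begin{equation}\label{mz}
\Big\|\sum_QZ_Q\Big\|_{L^p(\P)}\le C_p\Big(\sum_Q\|Z_Q\|_{L^p(\P)}^2\Big)^{1/2},\qquad p\ge2.
\end{equation}
It follows that \eqref{clt} also holds for $g_0=(\rho-\widehat\rho)e_0$. Indeed, \eqref{mz} with $\ell=1$ bounds $H_{r^2}(\rho-\E\rho)$. The function $\E\rho-\widehat\rho$ is periodic with mean zero, so its contribution is exponentially small.

For a random field $f$, $\alpha\ge0$ and $\kappa>0$, set
$$
[f]_{\alpha,\kappa}=\sup_{r\ge0}\ \operatorname*{ess\,sup}_{y\in\R^d}\ \frac{(1+r)^\alpha\,|H_{r^2}f(y)|}{(1+|y|+r)^{\kappa}} .
$$
We say that $f$ has \emph{order} $\alpha$ if $[f]_{\alpha,\kappa}$ has finite moments for every $\kappa>0$. Writing $H_{r^2}=H_{r^2/2}H_{r^2/2}$, one finds
\begin{equation}\label{grad}
|\nabla H_{r^2}f(y)|\le Cr^{-1}(1+r)^{-\alpha}(1+|y|+r)^\kappa[f]_{\alpha,\kappa}.
\end{equation}

\begin{lemma}\label{order}
Suppose that the moments of $\|f\|_{L^\infty(B(y,1))}$ are bounded uniformly in $y$. Suppose also that $\|H_{r^2}f(y)\|_{L^p(\P)}\le C_{p,\kappa}r^{\kappa-\alpha}$ for all $y\in\R^d$, $r\ge1$, $p<\infty$ and $\kappa>0$. Then $f$ has order $\alpha$.
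\end{lemma}

\begin{proof}
Fix $\kappa>0$ and $p\ge2(d+1)/\kappa$. Define $Z\ge0$ by
$$
Z^p=\sum_{z\in\mathbb Z^d}\frac{\|f\|^p_{L^\infty(z+[0,1]^d)}}{(1+|z|)^{d+1}}
+\sum_{n\ge0}2^{n(\alpha-\kappa/2)p}\int_{\R^d}\frac{|H_{4^n}f(z)|^p}{(1+|z|)^{d+1}}\,dz .
$$
The hypotheses, used with $\kappa/4$, show that $\E Z^p<\infty$. The first sum gives $|f(y)|\le CZ(1+|y|)^\kappa$, which settles the range $r\le2$.

If $2^{n+1}\le r<2^{n+2}$, write $H_{r^2}=H_{r^2-4^n}H_{4^n}$ and note that
$$
\Phi_{r^2-4^n}(y-z)\le C(1+|y|+r)^{d+1}(1+|z|)^{-d-1}.
$$
By Jensen's inequality, $|H_{r^2}f(y)|\le CZ(1+|y|+r)^{(d+1)/p}r^{\kappa/2-\alpha}$. Hence $[f]_{\alpha,\kappa}\le CZ$.
\end{proof}

Since $d\ge3$, the fields $\nabla\chi_j$ and $g_j$ have order $3/2$. If a scalar field $f$ has order $3/2$, then by \eqref{grad} the integral
$$
\mathcal Sf=-\int_0^\infty\widehat A\,\nabla H_tf\,dt
$$
converges locally uniformly. It defines a continuous vector field of order $1/2$ with $\dv\mathcal Sf=f$, and this field is stationary if $f$ is. We apply $\mathcal S$ to vector fields componentwise. The function $\sum_{k\ge1}(\mathcal S\partial_k\chi_j)_k$ has the same gradient as $\chi_j$, and we normalize $\chi_j$ to be equal to it. Thus $\chi_j$ is stationary and has order $1/2$.

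The gain over first-order homogenization comes from the following lemma.

\begin{lemma}\label{Klemma}
Let $K_{ij}=\chi_iJ_j-\chi_jJ_i$. There are deterministic vectors $\overline K_{ij}=-\overline K_{ji}$ such that $K_{ij}-\overline K_{ij}$ has order $1/3$.
\end{lemma}

\begin{proof}
Since $\chi_i\Ah e_j$ has order $1/2$, it is enough to prove that $F-\overline F$ has order $1/3$, where $F=\chi_ig_j$ and $\overline F=\E\int_{(0,1)^d}F$.

Let $Q$ be one of the cubes of side $\ell$ above, and let $N_Q$ be one plus the supremum over $Q$ of $\sum_k(|\chi_k|+|\nabla\chi_k|+|\mathcal Sg_k|)$. By stationarity, $\|N_Q\|_{L^p(\P)}\le C_{p,\kappa}\ell^\kappa$ for all $p$ and $\kappa>0$. For $k\ge1$ let $\chi_k^Q\in H_0^1(Q)$ solve $\dv(a(e_k+\nabla\chi_k^Q))=0$ in $Q$, and let $\chi^Q_0=0$. The random vector
$$
Y_Q=\fint_Q\chi_i^Q\big\{\A(e_j+\nabla\chi_j^Q)-\Ah e_j\big\}
$$
depends only on the coefficients in $Q$.

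The difference $\xi_k=\chi_k-\chi_k^Q$ solves $\dv(a\nabla\xi_k)=0$ in $Q$ and equals $\chi_k$ on $\partial Q$. We use the maximum principle, and we compare the energy of $\xi_k$ with that of $\chi_k\,(1-\operatorname{dist}(y,\partial Q))_+$. This gives
$$
|\xi_k|\le N_Q,\qquad \fint_Q|\nabla\xi_k|^2\le CN_Q^2\ell^{-1}.
$$
Now
$$
\fint_QF-Y_Q=\fint_Q\xi_i\,\dv\mathcal Sg_j+\fint_Q\chi_i^Q\,\A\nabla\xi_j .
$$
Integrating by parts in the first term, we obtain
\begin{equation}\label{local}
\Big|\fint_QF-Y_Q\Big|\le CN_Q^2\ell^{-1/2},\qquad |Y_Q|\le CN_Q^2 .
\end{equation}
Since $\E\fint_QF=\overline F$, this also gives $|\E Y_Q-\overline F|\le C_\kappa\ell^{2\kappa-1/2}$.

Let $r\ge1$, $\ell=\lceil r^{2/3}\rceil$ and $w_Q=\int_Q\Phi_{r^2}(y-z)\,dz$. Then $\sum w_Q=1$ and $\sum w_Q^2\le C(\ell/r)^d$. By the Poincar\'e inequality in $L^1(Q)$ and Minkowski's inequality,
$$
\Big\|H_{r^2}F(y)-\sum_Qw_Q\fint_QF\Big\|_{L^p(\P)}\le C_p\,\ell\,\|\nabla\Phi_{r^2}\|_{L^1}\le C_p\,\ell/r .
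$$
Together with \eqref{local}, and \eqref{mz} for $Z_Q=w_Q(Y_Q-\E Y_Q)$, this yields
$$
\|H_{r^2}F(y)-\overline F\|_{L^p(\P)}\le C_{p,\kappa}\ell^{2\kappa}\big\{\ell/r+\ell^{-1/2}+(\ell/r)^{d/2}\big\}\le C_{p,\kappa}r^{2\kappa-1/3}.
$$
Lemma \ref{order} finishes the proof.
\end{proof}

Let $\delta=1/252$ and
\begin{equation}\label{N}
\mathcal N=1+\sum_{i,j}\Big([\chi_j]_{1/3,\delta}+[\nabla\chi_j]_{0,\delta}+[g_j]_{4/3,\delta}+[K_{ij}-\overline K_{ij}]_{1/3,\delta}\Big).
\end{equation}
All moments of $\mathcal N$ are finite. From now on we fix a realization with $\mathcal N<\infty$, and the arguments are deterministic.

\section{Convergence rates in weighted norms}\label{s3}

In this section lengths are measured in units of a wavelength $1/m$, where $m\ge1$ and $h=\e m\le1$. We work in
$$
D=m\Omega\times(\R/2\pi m\mathbb Z),
$$
whose boundary is smooth uniformly in $m$. For a function $f(y)$ we write $f^h(x,s)=f(x/h)$. Put $N=\mathcal N\e^{-\delta}$. For $(x,s)\in D$ we have $x/h\in\e^{-1}\Omega$, and therefore
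\begin{equation}\label{sup}
|\chi_j^h|+|(\nabla\chi_j)^h|+|K_{ij}^h|\le CN\quad\text{in }D.
\end{equation}

\begin{lemma}\label{osc}
Let $w$ vanish near $\partial D$, and let $f$ be $\chi_j$ or $K_{ij}-\overline K_{ij}$. Then
\begin{align}
\Big|\int_Df^hw\Big|&\le CNh^{1/3}\|w\|_{W^{1,1}(D)},\label{o1}\\
\Big|\int_Dg_j^hw\Big|&\le CNh^{4/3}\|w\|_{W^{2,1}(D)},\label{o2}\\
\Big|\int_D(g_j^h\cdot\nabla z)\,w\Big|&\le CNh\int_D(|w|+|\nabla w|)|\nabla z|\qquad\text{for }w,z\in H^1(D).\label{o3}
\end{align}
\end{lemma}

\begin{proof}
Let $r=1/h\le1/\e$. All pointwise bounds below are on $\e^{-1}\Omega$ and follow from \eqref{grad} and \eqref{N}. We have
$$
f=H_{r^2}f-\dv\int_0^{r^2}\widehat A\nabla H_tf\,dt .
$$
The first term is at most $CNh^{1/3}$, and the integral is at most $CNh^{-2/3}$. One integration by parts, which produces a factor $h$, gives \eqref{o1}.

Next, $g_j=H_{r^2}g_j+\mathcal L_0V$ with $V=\int_0^{r^2}H_tg_j\,dt$, and
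$$
|H_{r^2}g_j|\le CNh^{4/3},\qquad|V|\le CNh^{-2/3},\qquad|\nabla V|\le CN .
$$
Two integrations by parts give \eqref{o2}.

Finally, $\dv V=0$. Hence $\mathcal L_0V_k=\partial_l\sigma_{kl}$, where $\sigma_{kl}=(\Ah\nabla V_l)_k-(\Ah\nabla V_k)_l$ is skew-symmetric and bounded by $CN$. Thus
$$
\int_D(\partial_l\sigma_{kl})^h\,\partial_kz\,w=-h\int_D\sigma_{kl}^h\,\partial_kz\,\partial_lw,
$$
and \eqref{o3} follows.
\end{proof}

Let $W>0$ be a Lipschitz function on $\overline D$ with
\begin{equation}\label{W}
|\nabla W|\le\tfrac12\mu^2W.
\end{equation}
We use the norms
$$
\|u\|_k=\sum_{n\le k}\|W\nabla^nu\|_{L^2(D)},\qquad\|u\|=\|u\|_0,\qquad\|u\|_\partial=\|Wu\|_{L^2(\partial D)}.
$$
A star, as in $\|z\|_k^*$, means that $W$ is replaced by $W^{-1}$. This weight also satisfies \eqref{W}, so every estimate below has a starred version.

Let $P_h=-\dv(\A^h\nabla)$ and $P_0=-\dv(\Ah\nabla)$, with Dirichlet conditions on $\partial D$. Let $B_h$ and $B_0$ be the bilinear forms of $P_h+1$ and $P_0+1$, and let $R_h$ and $R_0$ be the inverses of these operators. Taking $z=W^2u$ and using \eqref{W}, we get
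\begin{equation}\label{energy}
\|u\|_1\le C\sup\big\{B_h(u,z):\ z\in H_0^1(D),\ \|z\|_1^*\le1\big\}\quad\text{for }u\in H_0^1(D),
\end{equation}
and likewise for $B_0$. The weight is comparable to a constant on each unit ball. Local elliptic estimates and local trace inequalities therefore give
\begin{equation}\label{reg}
\|R_hF\|_1\le C\|F\|,\qquad\|R_0F\|_{k+2}\le C\|F\|_k\ \ (k=0,1),\qquad\|u\|_\partial\le C\|u\|_1,
\end{equation}
with $C$ independent of $m$, $h$ and $W$.

Let $\Gamma$ be the set of points of $D$ within distance $r_0h$ of $\partial D$, where $r_0=r_0(\Omega)>0$ is small. Integration along normals shows that
\begin{equation}\label{layer}
\|1_\Gamma u\|\le Ch^{1/2}\|u\|_\partial+Ch\|1_\Gamma\nabla u\|\le Ch^{1/2}\|u\|_1,\qquad\int_\Gamma|w|\le Ch\|w\|_{W^{1,1}(D)}.
\end{equation}
Choose a smooth function $0\le\eta\le1$ that vanishes near $\partial D$, equals $1$ outside $\Gamma$, and satisfies $|\nabla^k\eta|\le Ch^{-k}$ for $k\le2$. By \eqref{layer}, multiplication by $\eta$ is bounded on $W^{1,1}(D)$ uniformly in $h$.

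Given $F\in H^1(D)$, set
$$
u_h=R_hF,\qquad u_0=R_0F,\qquad p=\eta\nabla u_0,\qquad\widehat u=u_0+h\chi_i^hp_i,
$$
and
$$
b=\|\nabla u_0\|_\partial,\qquad\Theta=b+h\|F\|_1 .
$$
From \eqref{reg} and \eqref{layer} we obtain
\begin{equation}\label{ulayer}
\begin{gathered}
\|1_\Gamma\nabla^2u_0\|\le Ch^{1/2}\|F\|_1,\qquad\|1_\Gamma\nabla u_0\|\le Ch^{1/2}\Theta,\\
h\|\nabla p\|\le C\big(h^{1/2}b+h\|F\|_1\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{strong}
We have $\|u_h-\widehat u\|_1+\|u_h-u_0\|\le CN\big(h^{1/2}b+h\|F\|_1\big)$.
\end{lemma}

\begin{proof}
Note that
\begin{equation}\label{du}
\nabla\widehat u=(e_i+\nabla\chi_i)^hp_i+h\chi_i^h\nabla p_i+(1-\eta)\nabla u_0 .
\end{equation}
For $z\in H_0^1(D)$ we have $B_h(u_h,z)=B_0(u_0,z)$, and so
$$
B_h(\widehat u-u_h,z)=\int_D\big\{g_i^hp_i+h\chi_i^h\A^h\nabla p_i+(1-\eta)(\A^h-\Ah)\nabla u_0\big\}\cdot\nabla z+h\int_D\chi_i^hp_iz .
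$$
By \eqref{o3}, \eqref{sup} and \eqref{ulayer}, the right-hand side is at most $CN(h^{1/2}b+h\|F\|_1)\|z\|_1^*$. The lemma now follows from \eqref{energy} and the bound $\|\widehat u-u_0\|\le CNh\|F\|_1$.
\end{proof}

The next lemma improves the coefficient of $\|F\|_1$ from $h$ to $h^{4/3}$, at the price of a weaker norm.

\begin{lemma}\label{weak}
We have $\|R_0(u_h-u_0)\|\le CN^2h^{1/3}\Theta$.
\end{lemma}

\begin{proof}
The operator $R_0$ is symmetric and $\|R_0\phi\|_1^*\le C\|\phi\|^*$. It thus suffices to bound $\int_D(u_h-u_0)G$ when $\|G\|_1^*=1$. Call a quantity \emph{negligible} if its absolute value is at most $CN^2h^{1/3}\Theta$. Note that $h^{4/3}\|F\|_1\le h^{1/3}\Theta$.

Let $z_h=R_hG$, $z_0=R_0G$, $q=\eta\nabla z_0$ and $\widehat z=z_0+h\chi_j^hq_j$. The starred versions of \eqref{reg}, \eqref{layer} and Lemma \ref{strong} give $\|z_0\|_3^*\le C$ and
\begin{equation}\label{zlayer}
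\|1_\Gamma\nabla z_0\|^*+\|1_\Gamma\nabla^2z_0\|^*+h\|\nabla q\|^*\le Ch^{1/2},\qquad\|z_h-\widehat z\|_1^*\le CNh^{1/2}.
\end{equation}
In each product below, the weights $W$ and $W^{-1}$ cancel in the Cauchy inequality. The equations for $u_h$, $u_0$ and $z_h$ yield
\begin{equation}\label{dual}
\begin{aligned}
\int_D(u_h-u_0)G={}&B_h(u_h-\widehat u,z_h-\widehat z)+h\int_D\chi_j^h(Fq_j+Gp_j)\\
&-\big\{B_h(\widehat u,\widehat z)-B_0(u_0,z_0)\big\}.
\end{aligned}
\end{equation}
The first term is negligible by Lemma \ref{strong} and \eqref{zlayer}. The second is negligible by \eqref{o1}, since $\|Fq_j+Gp_j\|_{W^{1,1}}\le C\|F\|_1$. The same argument applies to
$$
\int_D(\widehat u\,\widehat z-u_0z_0)=h\int_D\chi_j^h(u_0q_j+z_0p_j)+O(N^2h^2\|F\|_1).
$$

It remains to treat $\int_D(\A^h\nabla\widehat u\cdot\nabla\widehat z-\Ah\nabla u_0\cdot\nabla z_0)$. We insert \eqref{du} and its analogue for $\widehat z$. A product containing a factor $1-\eta$ is supported in $\Gamma$, and is $O(N^2h\Theta)$ by \eqref{ulayer} and \eqref{zlayer}. For the same reason, $\Ah\nabla u_0\cdot\nabla z_0$ may be replaced by $\Ah p\cdot q$. The product of $h\chi_i^h\nabla p_i$ and $h\chi_j^h\nabla q_j$ contributes $O(N^2h^{1/2}\Theta)$. We are left with
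$$
\int_D\big\{J_i^h\cdot(e_j+\nabla\chi_j)^h-\Ah e_i\cdot e_j\big\}p_iq_j
+h\int_D\big\{\chi_j^h(J_i^h\cdot\nabla q_j)p_i+\chi_i^h(J_j^h\cdot\nabla p_i)q_j\big\}.
$$
Subtracting $\int_DJ_i^h\cdot\nabla(h\chi_j^hp_iq_j)=0$ turns this into $I_1+I_2$, where
$$
I_1=\int_D(g_i^h\cdot e_j)\,p_iq_j,\qquad I_2=h\int_D(K_{ij}^h\cdot\nabla p_i)\,q_j .
$$

For $I_1$, we differentiate $p_iq_j=\eta^2\partial_iu_0\,\partial_jz_0$ twice. By \eqref{ulayer} and \eqref{zlayer}, the terms with zero, one and two derivatives on $\eta^2$ have $L^1$ norms at most $C\|F\|_1$, $C(\|F\|_1+\Theta)$ and $Ch^{-1}\Theta$, respectively. Hence $\|p_iq_j\|_{W^{2,1}}\le Ch^{-1}\Theta$, and $I_1$ is negligible by \eqref{o2}.

In $I_2$, the term containing $\nabla\eta$ is $O(Nh\Theta)$. The other term is
$$
h\int_D\eta^2(K_{ij}^h\cdot\nabla\partial_iu_0)\,\partial_jz_0 .
$$
By \eqref{o1}, replacing $K_{ij}^h$ by $\overline K_{ij}$ costs $CNh^{4/3}\|F\|_1$. Replacing $\eta^2$ by $1$ then costs $Ch^2\|F\|_1$. Finally, $z_0=0$ on $\partial D$ and $\overline K_{ij}=-\overline K_{ji}$, so
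$$
\int_D(\overline K_{ij}\cdot\nabla\partial_iu_0)\,\partial_jz_0=-\int_D(\overline K_{ij}\cdot\nabla\partial_i\partial_ju_0)\,z_0=0 .
$$
Thus every term in \eqref{dual} is negligible.
\end{proof}

\section{Carleman estimates}\label{s4}

We begin with the classical estimate for constant coefficients \cite{FI,LR}. Its boundary term is essential for us, so we give the short proof.

\begin{lemma}\label{classical}
Let $(\mathcal M,\mathcal O)$ be $(\Omega,\omega)$ or $(\Omega\times\T,\omega\times\T)$, and let $B=I$ or $B=\Ah$, respectively. Suppose that $\psi\in C^\infty(\overline{\mathcal M})$ has no critical point outside $\mathcal O$, and that $B\nabla\psi\cdot n<0$ on $\partial\mathcal M$, where $n$ is the outward normal. Then there are $\nu,\tau_0,C\ge1$ such that, with $\varphi=e^{\nu\psi}$,
\begin{equation}\label{cl}
\begin{aligned}
&\tau^{3/2}\|e^{\tau\varphi}v\|_{L^2(\mathcal M)}+\tau^{1/2}\|e^{\tau\varphi}\nabla v\|_{L^2(\partial\mathcal M)}\\
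&\qquad\le C\|e^{\tau\varphi}\dv(B\nabla v)\|_{L^2(\mathcal M)}+C\tau^{3/2}\|e^{\tau\varphi}v\|_{L^2(\mathcal O)}
\end{aligned}
\end{equation}
for all $\tau\ge\tau_0$ and $v\in H^2(\mathcal M)\cap H_0^1(\mathcal M)$.
\end{lemma}

\begin{proof}
After linear changes of the variables $x$ and $s$, we may take $B=I$ and $\partial_n\psi<0$. Put $w=e^{\tau\varphi}v$ and
$$
w_1=\Delta w+\tau^2|\nabla\varphi|^2w,\qquad w_2=-2\tau\nabla\varphi\cdot\nabla w-2\tau(\Delta\varphi)w .
$$
Then $w_1+w_2=e^{\tau\varphi}\Delta v-\tau(\Delta\varphi)w$, so
$$
\int w_1w_2\le\|e^{\tau\varphi}\Delta v\|_{L^2}^2+C\tau^2\|w\|_{L^2}^2 .
$$
Since $w=0$ on $\partial\mathcal M$, the Rellich identity for the vector field $\nabla\varphi$ and integration by parts give
\begin{align*}
\int w_1w_2={}&\tau\int\big\{2\varphi''(\nabla w,\nabla w)+\Delta\varphi\,|\nabla w|^2\big\}
-\tau\int_{\partial\mathcal M}\partial_n\varphi\,|\partial_nw|^2\\
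&+\tau^3\int\big\{2\varphi''(\nabla\varphi,\nabla\varphi)-|\nabla\varphi|^2\Delta\varphi\big\}w^2-\tau\int(\Delta^2\varphi)w^2 .
\end{align*}
The two expressions in braces are bounded below by
$$
\nu\varphi\,(\nu|\nabla\psi|^2-C)|\nabla w|^2\quad\text{and}\quad\nu^3\varphi^3|\nabla\psi|^2(\nu|\nabla\psi|^2-C).
$$
Let $\mathcal O'\Subset\mathcal O$ be an open set containing the critical points of $\psi$. Fix $\nu$ so that $\nu|\nabla\psi|^2-C\ge1$ outside $\mathcal O'$. For large $\tau$ we obtain the square of \eqref{cl}, with the additional term $C\tau\|e^{\tau\varphi}\nabla v\|^2_{L^2(\mathcal O')}$ on the right. To remove it, multiply $\Delta v$ by $\zeta^2e^{2\tau\varphi}v$, where $\zeta\in C_0^\infty(\mathcal O)$ equals $1$ on $\mathcal O'$. This shows that
$$
\|e^{\tau\varphi}\nabla v\|_{L^2(\mathcal O')}^2\le C\tau^2\|e^{\tau\varphi}v\|^2_{L^2(\mathcal O)}+C\tau^{-2}\|e^{\tau\varphi}\Delta v\|^2_{L^2(\mathcal O)},
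$$
and \eqref{cl} follows.
\end{proof}

On $\partial\Omega$ we have $\nabla\psi_0=-|\nabla\psi_0|n\neq0$. The lemma therefore applies to $\psi_0$ in $\Omega$ and to $\psi_0+2\cos s$ in $\Omega\times\T$. The second case fixes $\nu$ in \eqref{weight}.

\begin{proof}[\bf Proof of Theorem \ref{carleman}]
Let $m=C_1\tau$ with $C_1=1+2\mu^{-2}\|\nabla\varphi\|_\infty$. We dilate $\Omega\times\T$ by the factor $m$ and use the notation of Section \ref{s3}, with
$$
W(x,s)=\exp\big(\tau\varphi(x/m,s/m)\big).
$$
Then \eqref{W} holds and $h\le C_1\e^{2/7}$. Since $\frac43\cdot\frac27-\frac5{14}=\frac1{42}$ and $3\delta=\frac1{84}$,
\begin{equation}\label{gamma}
\gamma:=N^3h^{1/3}+N^3h^{4/3}\tau^{1/2}\le C\mathcal N^3\e^{1/84}.
\end{equation}
Put $\e_0=c\,\mathcal N^{-252}$. If $c$ is small, then for $\e\le\e_0$ we have $h\le1$, and $\gamma$ is as small as we please.

Denote the dilated function again by $U$, the dilated set $\omega\times\T$ by $\mathcal O$, and let $f=P_hU$. We must show that
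\begin{equation}\label{goal}
\tau^{-1/2}\|U\|\le C\|f\|+C\tau^{-1/2}\|1_{\mathcal O}U\| .
\end{equation}
Since $U=R_h(U+f)$, we have $\|U\|_1\le C(\|U\|+\|f\|)$. We apply the results of Section \ref{s3} with $F=U$, so that $u_h=R_hU$ and $u_0=R_0U$. Let
$$
w=U-u_0=(u_h-u_0)+R_hf,\qquad v=R_0u_0 .
$$
Then
\begin{equation}\label{Pv}
P_0v=u_0-v=R_0w .
\end{equation}
By \eqref{reg} and Lemma \ref{strong},
$$
b\le\|\nabla v\|_\partial+C\|w\|,\qquad\|w\|\le C\|f\|+CN\big(h^{1/2}b+h\|U\|\big).
$$
As $Nh^{1/2}\le\gamma$ is small, these two inequalities imply
\begin{equation}\label{wbound}
\begin{gathered}
\|w\|\le C\|f\|+CN\big(h^{1/2}\|\nabla v\|_\partial+h\|U\|\big),\\
\Theta\le C\big(\|f\|+\|\nabla v\|_\partial+Nh\|U\|\big).
\end{gathered}
\end{equation}
From \eqref{Pv}, Lemma \ref{weak} and \eqref{gamma}, we now get
\begin{equation}\label{e1}
\|P_0v\|\le C\|f\|+CN^2h^{1/3}\Theta\le C\|f\|+C\gamma\big(\|\nabla v\|_\partial+\tau^{-1/2}\|U\|\big).
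\end{equation}
Also $U-v=w+R_0w$, so by \eqref{wbound},
\begin{equation}\label{e2}
\|U-v\|\le C\|f\|+C\gamma\big(\|\nabla v\|_\partial+\|U\|\big).
\end{equation}

In the dilated variables, \eqref{cl} reads
$$
\tau^{-1/2}\|v\|+\|\nabla v\|_\partial\le C\|P_0v\|+C\tau^{-1/2}\|1_{\mathcal O}v\| .
$$
Inserting \eqref{e1} and \eqref{e2}, we arrive at
$$
\tau^{-1/2}\|U\|+\|\nabla v\|_\partial\le C\|f\|+C\tau^{-1/2}\|1_{\mathcal O}U\|+C\gamma\big(\tau^{-1/2}\|U\|+\|\nabla v\|_\partial\big).
$$
The last term is absorbed by the left-hand side, and \eqref{goal} follows.
\end{proof}

\section{Uniform null controllability}\label{s5}

We return to the original variables. Let $L=\rho_\e^{-1}\mathcal L_\e$ with Dirichlet conditions, a positive self-adjoint operator in $L^2(\Omega,\rho_\e dx)$. In this section $\|\cdot\|$ and $\|\cdot\|_\omega$ denote the norms of $L^2(\Omega,\rho_\e dx)$ and $L^2(\omega,\rho_\e dx)$. For $\Lambda\ge1$, let $E_\Lambda$ be the span of the eigenfunctions of $L$ with eigenvalues at most $\Lambda$. For $u\in E_\Lambda$ define
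$$
O_\Lambda(u)=\sup_{k\ge0}\Lambda^{-k}\|L^ku\|_\omega .
$$
We first bound $\|u\|$ by $O_\Lambda(u)$, in two ways.

\begin{lemma}\label{low}
If $\e\le\e_0$ and $1\le\Lambda\le c\,\e^{-10/7}$, then $\|u\|\le e^{C\sqrt\Lambda}O_\Lambda(u)$ for $u\in E_\Lambda$.
\end{lemma}

\begin{proof}
Choose $\zeta\in C_0^\infty(-3,3)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-2,2]$. Regard
$$
U=\zeta(s)\cosh(s\sqrt L)\,u
$$
as a function on $\Omega\times\T$. Then $\mathcal P_\e U$ is supported in $\{2\le|s|\le3\}$ and has $L^2$ norm at most $Ce^{4\sqrt\Lambda}\|u\|$. Moreover $\|U(\cdot,s)\|\ge\|u\|$ for $|s|\le1$, and for all $s$,
$$
\|U(\cdot,s)\|_\omega\le\sum_{k\ge0}\frac{3^{2k}}{(2k)!}\|L^ku\|_\omega\le e^{3\sqrt\Lambda}O_\Lambda(u).
$$
We have $\varphi\ge e^\nu$ for $|s|\le1$ and $\varphi\le e^{\nu/2}$ for $2\le|s|\le3$. Theorem \ref{carleman} therefore gives
$$
\|u\|\le Ce^{-c\tau+4\sqrt\Lambda}\|u\|+Ce^{C\tau+3\sqrt\Lambda}O_\Lambda(u)
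$$
for $\tau_0\le\tau\le\e^{-5/7}$. We take $\tau=C_2\sqrt\Lambda$ with $C_2$ large and absorb the first term. This choice is allowed when $\Lambda\le C_2^{-2}\e^{-10/7}$.
\end{proof}

\begin{lemma}\label{high}
For all $0<\e\le1$, $\Lambda\ge1$ and $u\in E_\Lambda$,
$$
\|u\|\le\exp\big(C(\e^{-2}+\Lambda)^{2/3}\big)O_\Lambda(u).
$$
\end{lemma}

\begin{proof}
Let $v_k=\sqrt{a_\e}\,L^ku$. These functions belong to $H_0^1(\Omega)$ and satisfy
$$
\Delta v_k=\frac{\Delta\sqrt{a_\e}}{\sqrt{a_\e}}\,v_k-\frac{\rho_\e}{a_\e}\,v_{k+1}.
$$
By \eqref{ell} and \eqref{smooth}, $|\Delta v_k|\le C\e^{-2}|v_k|+C|v_{k+1}|$. In particular $v_k\in H^2(\Omega)$.

Let $\varphi_0$ be the weight that Lemma \ref{classical} associates with $\psi_0$ in $\Omega$, and put $n_k=\Lambda^{-k}\|e^{\tau\varphi_0}v_k\|_{L^2(\Omega)}$. The sequence $(n_k)$ is bounded because $u\in E_\Lambda$. By \eqref{cl},
$$
n_k\le C\tau^{-3/2}\big(\e^{-2}n_k+\Lambda n_{k+1}\big)+Ce^{C\tau}O_\Lambda(u).
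$$
Choose $\tau=C_3(\e^{-2}+\Lambda)^{2/3}$ with $C_3$ large, and take the supremum over $k$. The first term on the right is absorbed, and we obtain $\|u\|\le Cn_0\le Ce^{C\tau}O_\Lambda(u)$.
\end{proof}

If $\Lambda>c\,\e^{-10/7}$, then $\e^{-4/3}\le C\Lambda^{14/15}$. The two lemmas thus combine to give
\begin{equation}\label{spectral}
\|u\|\le\exp\big(\mathcal Y\Lambda^{14/15}\big)O_\Lambda(u)\qquad\text{for all }\Lambda\ge1,\ u\in E_\Lambda ,
\end{equation}
where $\mathcal Y=C$ if $\e\le\e_0$, and $\mathcal Y=C\e_0^{-4/3}$ if $\e_0<\e\le1$. What matters is that the exponent of $\Lambda$ is less than one.

\begin{remark}
If $Lu=\lambda u$ and $\lambda\ge1$, then $O_\lambda(u)=\|u\|_\omega$. Hence \eqref{spectral} gives the bound $\|u\|_\omega\ge\exp(-\mathcal Y\lambda^{14/15})\|u\|$ for all such eigenfunctions, uniformly in $\e$.
\end{remark}

Next we replace $O_\Lambda(u)$ by an observation in time. The argument uses analyticity in $t$, in the spirit of \cite{AEWZ}.

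\begin{lemma}\label{time}
Let $\mathcal Z=C\mathcal Y^2$ with $C$ large. For $\Lambda\ge1$ and $u\in E_\Lambda$,
$$
\|u\|\le\exp\big(\mathcal Z\Lambda^{15/16}\big)\Big(\int_0^{1/\Lambda}\|e^{-tL}u\|_\omega^2\,dt\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Assume $\|u\|=1$, and let $F(t)$ be the restriction of $e^{-tL/\Lambda}u$ to $\omega$. Then $\|F^{(k)}(t)\|_\omega\le1$ for all $k\ge0$ and $t\ge0$. Put $K=2\mathcal Y\Lambda^{14/15}$. By \eqref{spectral} with $2\Lambda$ in place of $\Lambda$, there is an integer $k\ge 0$ such that
$$
2^{-k}\|F^{(k)}(0)\|_\omega\ge e^{-K}.
$$
Necessarily $k\le2K$.

Let $F_n$ be the Taylor polynomial of $F$ at $0$ of degree $n\ge k$. Then $\|F-F_n\|_\omega\le1/(n+1)!$ on $[0,1]$. The Legendre polynomial of degree $j$ on $(0,1)$ has coefficients at most $8^j$ in absolute value, and $L^2$ norm $(2j+1)^{-1/2}$. Expanding in these polynomials, we see that each coefficient of $F_n$ has norm at most $16^n\|F_n\|_{L^2(0,1)}$. Consequently
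$$
e^{-K}\le k!\,16^n\Big(\|F\|_{L^2(0,1)}+\frac1{(n+1)!}\Big).
$$
Take $n=\lceil C_4K\rceil$ with a large absolute constant $C_4$. Then
$$
\frac{k!\,16^n}{(n+1)!}\le\frac{16^n}{(n+1-k)!}\le\frac12e^{-K},
$$
and so $\|F\|_{L^2(0,1)}\ge\exp(-CK\log(2K))$. To conclude, note that
$$
K\log(2K)\le CK^{225/224}\le C\mathcal Y^2\Lambda^{15/16},\qquad
\|F\|_{L^2(0,1)}^2=\Lambda\int_0^{1/\Lambda}\|e^{-tL}u\|^2_\omega\,dt.\qedhere
$$
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
We use the Lebeau--Robbiano iteration in the telescoping form of \cite{Mi}. Let $u(t)$ solve \eqref{free}, and let $I^2=\int_0^T\|u(t)\|_\omega^2\,dt$. For $j\ge0$ put
$$
t_j=2^{-j}T,\quad\ell_j=t_j-t_{j+1},\quad\Lambda_j=\big(2^{18}\mathcal Z/\ell_j\big)^{16},\quad S_j=\mathcal Z\Lambda_j^{15/16}.
$$
Then $\Lambda_j\ell_j/2=2^{17}S_j$ and $S_{j+1}=2^{15}S_j$.

Let $t'=t_{j+1}+\ell_j/2$, and let $\Pi$ be the orthogonal projection onto $E_{\Lambda_j}$. For $t\ge t'$,
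$$
\|(1-\Pi)u(t)\|\le e^{-2^{17}S_j}\|u(t_{j+1})\| .
$$
We apply Lemma \ref{time} to $\Pi u(t')$, noting that $t'+1/\Lambda_j\le t_j$. This gives
$$
\|u(t_j)\|\le\|u(t')\|\le e^{S_j}I+2e^{S_j-2^{17}S_j}\|u(t_{j+1})\| .
$$
Multiplying by $e^{-2S_j}$, we find
$$
e^{-2S_j}\|u(t_j)\|-e^{-2S_{j+1}}\|u(t_{j+1})\|\le e^{-S_j}I .
$$
Summation over $j$ yields $\|u(T)\|\le e^{2S_0}I$, and $S_0=C\mathcal Z^{16}T^{-15}=C\mathcal Y^{32}T^{-15}$. The theorem follows with $\mathcal X=C\e_0^{-128/3}$, since $\e\le\mathcal X^{-1}$ implies $\e\le\e_0$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
A function $f$ is a null control for $\theta$ if and only if
\begin{equation}\label{hum}
\int_\Omega\rho_\e\theta\,u_\e(x,T)\,dx+\int_0^T\!\!\!\int_\omega f(x,t)\,u_\e(x,T-t)\,dx\,dt=0
\end{equation}
for all solutions of \eqref{free}. By Theorem \ref{main} and the Riesz representation theorem, null controls exist, and the one of minimal norm satisfies
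\begin{equation}\label{norm}
\|f_\e\|_{L^2}=\sup\Big\{\int_\Omega\rho_\e\theta\,u_\e(x,T)\,dx:\ \|u_\e\|_{L^2(\omega\times(0,T))}\le1\Big\}\le CC_T\|\theta\|_{L^2}.
\end{equation}

For the convergence we use qualitative stochastic homogenization \cite[Chapter 7]{JKO}. Almost surely, $\rho_\e\rightharpoonup\widehat\rho$ weakly-$*$. Moreover, if $w_\e\in H_0^1(\Omega)$ and $\mathcal L_\e w_\e\to g$ in $H^{-1}(\Omega)$, then $w_\e\rightharpoonup\mathcal L_0^{-1}g$ in $H^1_0(\Omega)$.

Suppose that $u_\e$ solve \eqref{free} and that $u_\e(t)$ is bounded in $L^2(\Omega)$ for each $t>0$. By the spectral theorem, $u_\e$ is bounded in $C^2([t,\infty);H_0^1(\Omega))$ for each $t>0$. A subsequence therefore converges in $C^1_{\rm loc}((0,\infty);L^2(\Omega))$. Since $\mathcal L_\e u_\e=-\rho_\e\partial_tu_\e$, the limit $u$ solves the homogenized equation for $t>0$.

First take a fixed initial value in $H_0^1(\Omega)$. Then $\|u_\e(t)-u_\e(0)\|\le Ct^{1/2}\|\nabla u_\e(0)\|$, so $u$ has the same initial value. Passing to the limit in \eqref{hum}, we see that every weak limit of $f_\e$ is a null control for the homogenized problem. Let $f_0$ be the one of minimal norm, which is unique. It remains to prove that $\limsup\|f_\e\|_{L^2}\le\|f_0\|_{L^2}$.

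Along a sequence that realizes the upper limit, choose $u_\e$ attaining the supremum in \eqref{norm} up to $\e$. By Theorem \ref{main}, $u_\e(t)$ is bounded for each $t>0$. A subsequence thus converges to a homogenized solution $u$ on $t>0$, with $\|u\|_{L^2(\omega\times(0,T))}\le1$. We apply the homogenized version of \eqref{hum} to $u(\cdot+\sigma)$ with $\sigma>0$, and obtain
\begin{align*}
\limsup_{\e\to0}\|f_\e\|_{L^2}&\le\lim_{\sigma\to0}\int_\Omega\widehat\rho\,\theta\,u(x,T+\sigma)\,dx\\
&\le\|f_0\|_{L^2}\lim_{\sigma\to0}\|u\|_{L^2(\omega\times(\sigma,T+\sigma))}\le\|f_0\|_{L^2}.
\end{align*}
Hence $f_0$ is the only weak limit of $f_\e$ and the norms converge. The convergence is therefore strong.
\end{proof}

\end{document}
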